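# A large-deviation transference principle and the counting KŁR conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known transference principles give dense models for the subsets of a $p$-random subset of an $n$-set. They fail with probability at most $e^{-apn}$, where $a$ is a small constant. We prove a transference principle that fails with probability at most $e^{-tpn}$ for any prescribed $t$, in the same range of $p$. The models are carried by a bounded weight of relative entropy at most $t+o(1)$, and this trade-off is sharp. For small $t$ we recover the main theorem of Allen, Böttcher, Lada and Mergoni Cecchelli, now with polynomial constants. For large $t$ we show that, after deleting a few edges, the two-sided counting lemma holds in every subgraph of all but superexponentially few regular blow-ups of any fixed graph or hypergraph. This contains the counting KŁR conjecture of Gerke, Marciniszyn and Steger.

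## 1. Introduction

### 1.1 Setting

Let $V$ be a set of size $n$, let $0<p\le1$, and let $V_p$ be the binomial random subset of $V$. For $f,g:V\to\mathbb R$ and $Y\subseteq V$ write
$$\langle f,g\rangle=\frac1n\sum_{v\in V}f(v)g(v),\qquad \mu_Y=p^{-1}1_Y .$$

Let $k\ge2$, and let $S$ be a nonempty set of ordered $k$-tuples of distinct elements of $V$. For $s,s'\in S$, the expressions $s\cap s'$ and $s\cup s'$ refer to the underlying sets. As in [1], let $\Sigma$ be a family of functions $V\to[0,1]$ and $\Omega$ a family of functions $S\to[0,1]$, each containing the constant function $1$. For $\omega\in\Omega$ put
$$\Lambda_\omega(f_1,\dots,f_k)=\frac1{|S|}\sum_{s\in S}\omega(s)\prod_{j=1}^kf_j(s_j).$$

For a function $\nu\ge0$, let $\|f\|_\nu$ be the largest of the numbers
$$|\langle f,\sigma\rangle|\quad\text{and}\quad|\Lambda_\omega(h_1,\dots,h_{i-1},f,h_{i+1},\dots,h_k)|,$$
where $\sigma\in\Sigma$, $\omega\in\Omega$, $i\in[k]$ and $0\le h_j\le\nu$. This seminorm controls counts. If $0\le f_j,g_j\le\nu$ for all $j$, then replacing one argument at a time gives
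$$|\Lambda_\omega(f_1,\dots,f_k)-\Lambda_\omega(g_1,\dots,g_k)|\le\sum_j\|f_j-g_j\|_\nu. \tag{1}$$

For $c,C\ge1$, call $(S,\Sigma,\Omega)$ **$(c,C,p)$-admissible** if $|\Sigma|,|\Omega|\le e^{pn/C}$ and, with $\tau=p/C$,
$$\frac n{|S|^2}\sum_{\substack{s,s'\in S\\ s\cap s'\ne\emptyset}}\tau^{1-|s\cap s'|}\le c. \tag{2}$$

Admissibility is preserved when $C$ is decreased. The codegree conditions $\Delta_j(S)\le c\tau^{j-1}|S|/n$ of [1] imply (2) with $c(k+1)^k$ in place of $c$, because at most $|S|\binom kjk^j\Delta_j(S)$ pairs have $|s\cap s'|=j$. By Cauchy–Schwarz, at least $|S|^2/n^2$ pairs agree in their first two entries, so (2) forces
$$pn\ge C/c. \tag{3}$$

### 1.2 Previous results

**Transference.** Allen, Böttcher, Lada and Mergoni Cecchelli [1, Theorems 2.7 and 3.4] extended work of Conlon and Gowers [3] and Schacht [15] as follows. Assume the codegree conditions, the above bounds on $|\Sigma|$ and $|\Omega|$, and $pn\ge\log^Cn$, where $C=C(k,r,c,\varepsilon)$ and $n$ are large. Then with probability at least $1-e^{-pn/C}$, the set $V_p$ has a subset $\tilde X$ of size at least $(1-\varepsilon)pn$ with this property: for every decomposition $\mu_{\tilde X}=f_1+\dots+f_r$ into nonnegative functions, there is a partition $V=Z_1\cup\dots\cup Z_r$ with $\|f_i-1_{Z_i}\|_{1+\mu_{\tilde X}}\le\varepsilon$. (Their norm agrees with this one up to a factor $2^{k-1}$.)

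Nenadov [11] gave a simpler proof of a version without colours or subcounts. His version needs only the second-moment condition (2) and has no logarithmic restriction on $pn$. Its failure probability is again $e^{-apn}$ with $a$ small. Neither paper states a polynomial bound for $C$ in terms of $1/\varepsilon$.

**The counting KŁR conjecture.** Fix a graph $H$. Replace each vertex by a set of $N$ vertices and each edge by a bipartite graph with $m$ edges. Such a bipartite graph is *$(\varepsilon)$-regular* if any two subsets of its two sides, each of size at least $\varepsilon N$, span density $(1\pm\varepsilon)m/N^2$. A copy of $H$ is *canonical* if each vertex lies in its own class.

> **Conjecture** (Gerke, Marciniszyn and Steger [6]). For all $H$ and $\beta,\delta>0$ there are $\varepsilon,C,N_0>0$ such that the following holds for $N\ge N_0$ and $m\ge CN^{2-1/m_2(H)}$. At most $\beta^m\binom{N^2}m^{e(H)}$ of these graphs have all their pairs $(\varepsilon)$-regular and contain fewer than $(1-\delta)N^{v(H)}(m/N^2)^{e(H)}$ canonical copies of $H$.

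The container method gives one copy [2, 14], and even a small positive fraction of the expected number [14]. The conjecture was proved for $K_3$ in [6] and for $K_4$ by Veeranonchai [16], who reports that Nenadov's unpublished master's thesis treats $K_4$, $K_5$ and $K_6$. The counting lemmas of [1, 4, 11] concern subgraphs of a typical random graph and do not give the bound $\beta^m$. The authors of [1] state that their principle does not yield the conjecture.

Nenadov [11] mentions an unpublished paper of his on the "strong counting KŁR conjecture". I have not seen it. It may well prove the conjecture as stated above, and I make no priority claim for that special case of Theorem 3.

### 1.3 New results

For $w:V\to[0,\infty)$ define
$$\operatorname{Ent}(w)=\langle 1,\;w\log w-w+1\rangle\ge0 .$$

**Theorem 1.** *For all $k\ge2$ and $c\ge1$ there is $A$ such that the following holds. Let $0<\varepsilon\le\alpha\le1/2$ and $t\ge\alpha$, and put*
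$$K=e^{4t/\alpha},\qquad C=\varepsilon^{-At/\alpha}.$$
*Let $(S,\Sigma,\Omega)$ be $(c,C,p)$-admissible and let $X=V_p$. With probability at least $1-e^{-tpn}$ there are $\tilde X\subseteq X$ and $w:V\to[0,K]$ such that:*

1. *$|X\setminus\tilde X|\le\alpha pn$ and $\operatorname{Ent}(w)\le t+\alpha$.*
2. *For every $1\le r\le n$ and all nonnegative $f_1,\dots,f_r$ with sum $\mu_{\tilde X}$, there is a partition $V=Z_1\cup\dots\cup Z_r$ with*
$$\|f_i-w1_{Z_i}\|_{1+w+\mu_{\tilde X}}\le\varepsilon\qquad\text{for all }i.$$

By (1), every colouring of $\tilde X$ has a model on the weighted set $(V,w)$ in which all coloured $\omega$-counts are correct to within $k\varepsilon$. The same $\tilde X$ and $w$ serve for all colourings, and $K$ does not depend on $\varepsilon$.

**The exponent $t$ is sharp.** Write $\chi(x)=x\log x-x+1$. Given $t'>t$, choose $x>1$ with $t<\chi(x)<t'$. Let $\alpha$ be so small that $x-2\alpha>1$ and $\chi(x-2\alpha)>t+\alpha$. If $|X|\ge xpn$, the conclusion would force $\langle w,1\rangle\ge x-2\alpha$. Jensen's inequality would then give $\operatorname{Ent}(w)>t+\alpha$. So when $p\to0$ and $pn\to\infty$, the conclusion fails with probability at least $e^{-(\chi(x)+o(1))pn}>e^{-t'pn}$.

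For small $t$ the weight can be removed.

**Corollary 2.** *For all $k\ge2$ and $c\ge1$ there are $A',a>0$ such that the following holds. Let $0<\varepsilon\le1/2$ and let $(S,\Sigma,\Omega)$ be $(c,\varepsilon^{-A'},p)$-admissible. With probability at least $1-e^{-a\varepsilon^2pn}$, the set $X=V_p$ has a subset $\tilde X$ with $|X\setminus\tilde X|\le\varepsilon pn$ and $|\tilde X|\ge(1-\varepsilon)pn$ that has the following property. For every $1\le r\le n$ and all nonnegative $f_1,\dots,f_r$ with sum $\mu_{\tilde X}$, some partition $V=Z_1\cup\dots\cup Z_r$ satisfies $\|f_i-1_{Z_i}\|_{1+\mu_{\tilde X}}\le\varepsilon$ for all $i$.*

This contains [1, Theorems 2.7 and 3.4], whose first assertions are the case $r=1$. The constant $C$ is now polynomial in $1/\varepsilon$ and independent of $r$. For $p\le1/2$ the order $\varepsilon^2$ in the exponent is optimal, since the conclusion requires $|X|\ge(1-\varepsilon)pn$.

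For large $t$ we obtain a counting lemma. Let $H$ be a $q$-uniform hypergraph with edges $e_1,\dots,e_k$ which has no isolated vertices and is not a matching. Put
$$\kappa=\max_{i\ne j}|e_i\cap e_j|,\qquad m_q(H)=\max_{H'\subseteq H,\ e(H')\ge2}\frac{e(H')-1}{v(H')-q}.$$
Let $V_j=[N]^{e_j}$, and regard these sets as disjoint. An *$(N,m)$-blow-up* of $H$ is a set $G=G_1\cup\dots\cup G_k$ with $G_j\subseteq V_j$ and $|G_j|=m$. Put $p=m/N^q$. For a function $g$ on $\bigcup_jV_j$ with restrictions $g_j$, let
$$d_H(g)=\mathbb E_{x\in[N]^{V(H)}}\prod_jg_j(x|_{e_j}).$$
Thus $F\subseteq G$ contains exactly $d_H(\mu_F)\,p^kN^{v(H)}$ canonical copies of $H$.

A *box* in $V_j$ is a set of the form $\{x:x|_I\in E_I\text{ for all }I\in\binom{e_j}\kappa\}$, where $E_I\subseteq[N]^I$. Let $\|g_j\|_\square$ be the maximum of $|\mathbb E_{V_j}[g_j1_E]|$ over all boxes $E$. For graphs this is the usual cut norm. Call $G$ *$\varepsilon$-uniform* if $\|\mu_{G_j}-1\|_\square\le\varepsilon$ for all $j$.

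**Theorem 3.** *For every such $H$ and all $\beta,\delta\in(0,1)$ there are $\varepsilon,C_0>0$ such that the following holds whenever $C_0N^{q-1/m_q(H)}\le m\le N^q$. Apart from at most $\beta^m\binom{N^q}m^k$ exceptions, every $\varepsilon$-uniform $(N,m)$-blow-up $G$ has a subgraph $\tilde G$ with $|G\setminus\tilde G|\le\delta m$ such that:*

*(a) For every $F\subseteq\tilde G$ and every $[0,1]$-valued $g$,*
$$|d_H(\mu_F)-d_H(g)|\le\sum_j\|\mu_{F\cap V_j}-g_j\|_\square+\delta .$$

*(b) $\tilde G$ contains $(1\pm\delta)p^kN^{v(H)}$ canonical copies of $H$.*

The conjecture of [6] follows from the lower bound in (b) with $q=2$. Theorem 3 goes further in three ways: it covers hypergraphs, it gives upper bounds, and it applies to all subgraphs of $\tilde G$ at once.

Section 5 uses the sharp exponent to find the lower-tail rate of the Ramsey multiplicity of a random set.

### 1.4 Method and tools

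The proof uses three known ideas:

- the deletion method of Rödl and Ruciński [13];
- approximation of test functions from small random samples, as in Nenadov [10, 11], which is related to the random splitting in [1, 3];
- the duality proof of the dense model theorem [7, 12], in the coloured form of [1].

The new ingredients are a uniform bound on likelihood ratios (Step 3) and a minimax problem with an entropy term (Step 4). That problem chooses the weight and the deleted set together.

We use two standard results. The first is the minimax theorem: $\min\max=\max\min$ for a continuous convex–concave function on a product of compact convex subsets of Euclidean spaces. The second is Hoeffding's inequality: a sum of $j$ independent variables, each confined to an interval of length $1$, differs from its mean by more than $x$ with probability at most $2e^{-2x^2/j}$.

## 2. Proof of Theorem 1

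### Constants

Put $R=4t/\alpha$, so that $K=e^R$, and define
$$b=\log\frac8\alpha,\qquad \alpha_0=\frac\alpha{8b},\qquad M=4^kc\,e^{4kt/\alpha_0},$$
$$\gamma=\frac\varepsilon{4(2K)^k},\qquad B=\frac M\gamma,\qquad \eta=\frac\gamma B,\qquad L=\frac{2t}\eta,$$
$$J=\left\lceil(4KML/\alpha)^2\right\rceil,\qquad \ell=J^2(J+1),\qquad \delta=\ell^{-4}.$$
Then $\eta\le\gamma\le\varepsilon/4$, and
$$\ell\ge J\ge64K^2M^2/\eta^2,\qquad \ell\ge\max\{4/\alpha,\,K,\,t,\,3k+2,\,16\}. \tag{4}$$

Let $P=\varepsilon^{-t/\alpha}\ge2$. The numbers $1/\varepsilon$, $1/\alpha$ and $t$ are at most $P$. Also $K\le P^6$ and $M=4^kc(8/\alpha)^{32kt/\alpha}\le4^kcP^{128k}$. Hence $\ell\le P^{O_{k,c}(1)}$, and we may choose $A=A(k,c)$ so that $C=P^A\ge c\ell^{10}$. By (3),
$$pn\ge\ell^{10},\qquad \delta pn\ge\sqrt{pn},\qquad |\Sigma|,|\Omega|\le e^{\delta pn}. \tag{5}$$

### Step 1. Deletion

For $Y\subseteq V$ put $\nu_Y=1+\mu_Y$ and
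$$Q(Y)=\langle\nu_Y,1\rangle+\frac n{|S|^2}\sum_{s\cap s'\neq\emptyset}\tau^{1-|s\cap s'|}\prod_{v\in s\cup s'}\nu_Y(v).$$
Call $Y$ *tame* if $Q(Y)\le M$.

**Lemma 4.** *With probability at least $1-e^{-2tpn}$, the set $X$ has a tame subset $Y$ with $|X\setminus Y|\le\alpha_0pn$.*

*Proof.* By (2), $\mathbb EQ(X)\le2+2^{2k-1}c\le4^kc$. Expanding the products gives $Q(Y)=\sum_{I\subseteq Y}q_I$, where the coefficients $q_I\ge0$ do not depend on $Y$ and vanish for $|I|>2k$.

Let $j=\lceil\alpha_0pn/(2k)\rceil$. Let $Z$ be the sum of $q_{I_1}\cdots q_{I_j}$ over all $j$-tuples of pairwise disjoint, possibly empty, subsets of $X$. By independence, $\mathbb EZ\le(4^kc)^j$.

Suppose that $X$ has no subset as in the statement. Deleting at most $2k(j-1)\le\alpha_0pn$ elements from $X$ then always leaves a set with $Q>M$. Summing over $I_j,I_{j-1},\dots,I_1$ in turn gives $Z\ge M^j$. By Markov's inequality this has probability at most $e^{-4ktj/\alpha_0}\le e^{-2tpn}$. ∎

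### Step 2. Approximating tests from small subsets

For $i\in[k]$, $\omega\in\Omega$ and functions $h=(h_j)_{j\ne i}$, put
$$\phi_{i,\omega,h}(x)=\frac n{|S|}\sum_{s\in S:\,s_i=x}\omega(s)\prod_{j\ne i}h_j(s_j).$$
Then $\langle f,\phi_{i,\omega,h}\rangle=\Lambda_\omega(h_1,\dots,f,\dots,h_k)$, with $f$ in position $i$.

Let $\rho=\delta p/(4M)$. Since $\tau/\rho\le4M\ell^{-6}$, (4) gives
$$\tau\le\rho,\qquad M\sqrt{\tau/\rho}\le\gamma/4. \tag{6}$$
For $W\subseteq V$, let $\operatorname{Samp}(W)$ be the set of functions $\phi_{i,\omega,h}$ in which every $h_j$ equals $\rho^{-1}1_{T_j}$ for some $T_j\subseteq W$. By (5),
$$|\operatorname{Samp}(W)|\le ke^{(k+1)\delta pn}\qquad\text{if }|W|\le\delta pn. \tag{7}$$

Fix a tame set $Y$. Write $\nu=\nu_Y$ and $\operatorname{dist}(\phi,\psi)=\langle\nu,|\phi-\psi|\rangle$. A *$Y$-test* is a function $\phi=\phi_{i,\omega,h}$ with $0\le h_j\le\nu$ for all $j\neq i$. We fix one such representation for each $Y$-test.

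Let $U=(U_v)_{v\in V}$ consist of independent uniform variables in $[0,1]$. Noting that $\rho\nu\le1$, define
$$W=\{v:U_v<\rho\nu(v)\},\qquad \hat h_j(v)=\rho^{-1}1[U_v<\rho h_j(v)],\qquad \hat\phi=\phi_{i,\omega,\hat h}.$$
Then $\hat\phi\in\operatorname{Samp}(W)$. Say that $U$ *captures* $\phi$ if $|W|\le\delta pn$ and $\operatorname{dist}(\phi,\hat\phi)\le\gamma$.

**Lemma 5.** *Every $Y$-test $\phi$ satisfies $\langle\nu,\phi^2\rangle\le M$ and is captured with probability at least $1/2$.*

*Proof.* Put $\xi_s=\prod_{j\ne i}\hat h_j(s_j)$. The entries of $s$ are distinct, so $\mathbb E\hat\phi=\phi$.

Suppose that $s_i=s'_i=x$. The product $\xi_s\xi_{s'}$ is at most $\rho^{-2(k-1)}$. It vanishes unless all $2k-|s\cap s'|-1$ elements of $(s\cup s')\setminus\{x\}$ lie in $W$. Therefore
$$\nu(x)\,\mathbb E[\xi_s\xi_{s'}]\le\rho^{1-|s\cap s'|}\prod_{v\in s\cup s'}\nu(v).$$
Summing and using $\rho\ge\tau$ gives $\langle\nu,\phi^2\rangle\le\mathbb E\langle\nu,\hat\phi^2\rangle\le Q(Y)\le M$.

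If $s\cap s'=\{x\}$, then $\xi_s$ and $\xi_{s'}$ are independent. So only pairs with $|s\cap s'|\ge2$ contribute to the variance of $\hat\phi(x)$. For these pairs $\rho^{1-|s\cap s'|}\le(\tau/\rho)\tau^{1-|s\cap s'|}$. Hence
$$\mathbb E\langle\nu,(\hat\phi-\phi)^2\rangle\le M\tau/\rho .$$
By Cauchy–Schwarz, the bound $\langle\nu,1\rangle\le M$ and (6), we get $\mathbb E\operatorname{dist}(\phi,\hat\phi)\le\gamma/4$. Also $\mathbb E|W|\le\rho Mn=\delta pn/4$. Two applications of Markov's inequality finish the proof. ∎

Let $U^1,\dots,U^{N_*}$ be independent copies of $U$, independent of $X$, where $N_*=\lceil(pn)^2\rceil$. Put $W_0^a=\{v:U^a_v<\rho\}$. For $T\subseteq V$, let $\Psi(T)$ consist of the zero function, the members of $\Sigma$, and all functions $\min(\psi/B,1)$ with
$$\psi\in\operatorname{Samp}(W_0^a\cup T'),\qquad a\le N_*,\quad T'\subseteq T,\quad |W_0^a\cup T'|\le\delta pn.$$
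**The family $\Psi(T)$ depends only on $T$ and the $U^a$, and not on $X$ or $Y$.** It is increasing in $T$. By (5) we have $2+kN_*\le(pn)^3\le e^{\delta pn}$, so (7) gives
$$|\Psi(T)|\le2^{|T|}e^{3k\delta pn}. \tag{8}$$

**Lemma 6.** *Fix a tame set $Y$. With probability at least $1-e^{-2tpn}$ over the $U^a$, there is a family $\mathcal A\supseteq\Sigma\cup\{0\}$ of at most $e^{3k\delta pn}$ functions $V\to[0,1]$ such that:*

*(i) every $\psi\in\mathcal A$ lies in $\Psi(T)$ for some $T\subseteq Y$ with $|T|\le\delta pn$;*

*(ii) for every $Y$-test $\phi$ there is $\psi\in\mathcal A$ with $\operatorname{dist}(\phi,B\psi)\le4\gamma$.*

*Proof.* Let $\mathcal N$ be any finite set of $Y$-tests whose pairwise distances exceed $2\gamma$. By Lemma 5, some outcome of $U$ captures at least half of them. The corresponding functions $\hat\phi$ are distinct and lie in the same set $\operatorname{Samp}(W)$. By (7), $|\mathcal N|\le2ke^{(k+1)\delta pn}$.

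We may therefore fix a maximal such set $\mathcal N$, depending only on $Y$. The probability that some member of $\mathcal N$ is captured by none of the $U^a$ is at most
$$|\mathcal N|2^{-N_*}\le e^{pn}2^{-(pn)^2}\le e^{-2tpn}.$$

Suppose every member is captured. For each $\phi'\in\mathcal N$ choose $a$ such that $U^a$ captures $\phi'$, and take the function $\psi=\min(\hat\phi'/B,1)$. Let $\mathcal A$ consist of these functions together with $\Sigma\cup\{0\}$. Its size is as claimed.

Since $\nu\ge1$ everywhere and $\nu=1$ outside $Y$, the set $W$ defined by $U^a$ equals $W_0^a\cup T$ with $T=W\cap Y$. This proves (i).

By maximality, any $Y$-test $\phi$ is within distance $2\gamma$ of some $\phi'\in\mathcal N$. Pointwise,
$$|\phi-\min(\hat\phi',B)|\le(\phi-B)_++|\phi-\hat\phi'|\le\phi^2/B+|\phi-\hat\phi'|.$$
So $\operatorname{dist}(\phi,B\psi)\le M/B+3\gamma=4\gamma$, which proves (ii). ∎

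### Step 3. A uniform likelihood bound

For $Y\subseteq V$ and $\theta:V\to\mathbb R$ put
$$\mathcal L_Y(\theta)=\langle\mu_Y,\theta\rangle-\langle1,e^\theta-1\rangle .$$

For a family $\mathcal F$ of functions, let $\operatorname{Av}(\mathcal F)$ be the set of averages of $J$ members of $\mathcal F$, with repetition allowed. For a finite family $\mathcal F$ of $[0,1]$-valued functions, define
$$\mathcal D(\mathcal F)=\{\pm\max(u_0,\dots,u_J):u_i\in\operatorname{Av}(\mathcal F\cup-\mathcal F)\},$$
$$\Theta(\mathcal F)=\{\max(-b,\min(R,Ld)):d\in\operatorname{Av}(\mathcal D(\mathcal F))\}.$$
The family $\mathcal D(\mathcal F)$ is symmetric, contains $\mathcal F$, and consists of $[-1,1]$-valued functions. Each member of $\Theta(\mathcal F)$ is built from at most $\ell$ members of $\mathcal F$. Counting the choices of members and signs gives
$$2|\mathcal D(\mathcal F)|\le(4|\mathcal F|)^\ell,\qquad|\Theta(\mathcal F)|\le(4|\mathcal F|)^\ell. \tag{9}$$

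**Lemma 7.** *Fix any outcome of the $U^a$. With probability at least $1-e^{-(t+\alpha/4)pn}$ over $X$, we have*
$$\mathcal L_X(\theta)\le t+\alpha/2$$
*for all $T\subseteq X$ with $|T|\le\ell\delta pn$ and all $\theta\in\Theta(\Psi(T))$.*

*Proof.* Fix $T\subseteq V$ and a function $\theta\le R$. We have
$$pn\,\mathcal L_X(\theta)=\sum_{v\in X}\theta(v)-p\sum_{v\in V}(e^{\theta(v)}-1),$$
so $\mathbb E[1_{T\subseteq X}\,e^{pn\mathcal L_X(\theta)}]$ is a product over $v\in V$. Write $y_v=p(e^{\theta(v)}-1)\ge-1$. The factor for $v\notin T$ is $(1+y_v)e^{-y_v}\le1$. The factor for $v\in T$ is $pe^{\theta(v)}e^{-y_v}\le eKp$. By Markov's inequality,
$$\mathbb P\big(T\subseteq X,\ \mathcal L_X(\theta)>t+\alpha/2\big)\le(eKp)^{|T|}e^{-(t+\alpha/2)pn}.$$

If $|T|\le\ell\delta pn$, then (4), (8) and (9) give $|\Theta(\Psi(T))|\le e^{2\ell^2\delta pn}$. Moreover,
$$\sum_{|T|\le\ell\delta pn}(eKp)^{|T|}\le\delta^{-\ell\delta pn}(1+\delta eKp)^n\le e^{(\ell\delta\log(1/\delta)+eK\delta)pn}.$$
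Since $\delta=\ell^{-4}$, (4) gives
$$2\ell^2\delta+\ell\delta\log(1/\delta)+eK\delta\le9\ell^{-2}\le\alpha/4 .$$
The union bound finishes the proof. ∎

When the conclusion of Lemma 4 holds, choose $Y$ as a function of $X$ alone, and apply Lemma 6 to it. The conclusions of Lemmas 4, 6 and 7 then hold together, except with probability at most
$$2e^{-2tpn}+e^{-(t+\alpha/4)pn}\le e^{-tpn}.$$
The conclusion of Theorem 1 is a property of $X$ alone, so it suffices to derive it for such an outcome.

Fix such an outcome, with its $X$, $Y$ and $\mathcal A$. Write $\nu=\nu_Y$ and $\mathcal D=\mathcal D(\mathcal A)$. By Lemma 6(i), each member of $\Theta(\mathcal A)$ lies in $\Theta(\Psi(T))$ for some $T\subseteq X$ with $|T|\le\ell\delta pn$. Hence
$$\mathcal L_X(\theta)\le t+\alpha/2\qquad\text{for all }\theta\in\Theta(\mathcal A). \tag{10}$$

### Step 4. The weight and the set $\tilde X$

**Lemma 8.** *Every $\theta\in L\cdot\operatorname{conv}(\mathcal D)$ satisfies $\mathcal L_Y(\min(\theta,R))\le t+\alpha$.*

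*Proof.* Write $\theta/L$ as the mean of a random member of $\mathcal D$, and let $d$ be the average of $J$ independent copies of it. Then $\mathbb E|\theta(v)-Ld(v)|\le L/\sqrt J$ for every $v$. So some $d\in\operatorname{Av}(\mathcal D)$ satisfies
$$\langle\nu,|\theta-Ld|\rangle\le ML/\sqrt J\le\alpha/(4K).$$
Put $\theta_1=\min(Ld,R)$. The maps $x\mapsto\min(x,R)$ and $x\mapsto e^{\min(x,R)}$ are both $K$-Lipschitz, so
$$\mathcal L_Y(\min(\theta,R))\le\mathcal L_Y(\theta_1)+\alpha/4 .$$

Now put $\theta_2=\max(\theta_1,-b)\in\Theta(\mathcal A)$. Since $\theta_2\ge-b$ and $|X\setminus Y|\le\alpha_0pn$,
$$\langle\mu_Y,\theta_1\rangle\le\langle\mu_Y,\theta_2\rangle\le\langle\mu_X,\theta_2\rangle+b\alpha_0 .$$
Also $e^{\theta_2}\le e^{\theta_1}+e^{-b}$. Therefore
$$\mathcal L_Y(\theta_1)\le\mathcal L_X(\theta_2)+b\alpha_0+e^{-b}=\mathcal L_X(\theta_2)+\alpha/4 .$$
The lemma now follows from (10). ∎

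**Lemma 9.** *There are $\tilde X\subseteq Y$ and $w:V\to[0,K]$ with $|X\setminus\tilde X|\le\alpha pn$, $\operatorname{Ent}(w)\le t+\alpha$, and*
$$|\langle\mu_{\tilde X}-w,d\rangle|\le2\eta\qquad\text{for all }d\in\mathcal D. \tag{11}$$

*Proof.* For $0\le f\le\mu_Y$, $0\le w\le K$ and $\theta\in L\cdot\operatorname{conv}(\mathcal D)$, consider
$$\Gamma(f,w;\theta)=\operatorname{Ent}(w)+R\langle\mu_Y-f,1\rangle+\langle f-w,\theta\rangle .$$
This function is continuous, convex in $(f,w)$ and affine in $\theta$.

Given $\theta$, put $\theta'=\min(\theta,R)$, and take $f=\mu_Y1_{\{\theta\le R\}}$ and $w=e^{\theta'}$. Then
$$R\langle\mu_Y-f,1\rangle+\langle f,\theta\rangle=\langle\mu_Y,\theta'\rangle$$
and
$$\operatorname{Ent}(w)-\langle w,\theta\rangle\le\operatorname{Ent}(w)-\langle w,\theta'\rangle=-\langle1,e^{\theta'}-1\rangle .$$
So $\Gamma(f,w;\theta)\le\mathcal L_Y(\theta')\le t+\alpha$ by Lemma 8.

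By the minimax theorem, a single pair $(f,w)$ satisfies this bound for all $\theta$. As $\mathcal D$ is symmetric, this means that
$$\operatorname{Ent}(w)+R\langle\mu_Y-f,1\rangle+L\max_{d\in\mathcal D}|\langle f-w,d\rangle|\le t+\alpha\le2t .$$
All three terms are nonnegative. Hence
$$\operatorname{Ent}(w)\le t+\alpha,\qquad\langle\mu_Y-f,1\rangle\le\alpha/2,\qquad\max_{d\in\mathcal D}|\langle f-w,d\rangle|\le\eta .$$

Put each $v\in Y$ into $\tilde X$ independently with probability $pf(v)$. Since $|Y|\le Mpn$, Hoeffding's inequality gives, for each $d\in\mathcal D$,
$$\mathbb P\big(|\langle\mu_{\tilde X}-f,d\rangle|>\eta\big)\le2e^{-2\eta^2pn/M}\le2e^{-2pn/\ell}.$$
By (9), $2|\mathcal D|\le e^{\ell(3k+2)\delta pn}\le e^{pn/\ell^2}$. So some $\tilde X$ satisfies $|\langle\mu_{\tilde X}-f,d\rangle|\le\eta$ for all $d\in\mathcal D$, which gives (11). Finally $1\in\mathcal D$, so
$$|X\setminus\tilde X|\le(\alpha_0+\alpha/2+\eta)pn\le\alpha pn. \qquad∎$$

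This proves part 1 of Theorem 1.

### Step 5. Models for all colourings

Let $r\le n$, and let $f_1,\dots,f_r\ge0$ have sum $\mu_{\tilde X}$. We first find $g_1,\dots,g_r\ge0$ with sum $w$ such that
$$|\langle f_i-g_i,\psi\rangle|\le3\eta\qquad\text{for all }i\in[r],\ \psi\in\mathcal A. \tag{12}$$

Call an $r$-tuple of functions *basic* if one entry lies in $\mathcal A\cup-\mathcal A$ and all the others are zero. By the minimax theorem, it suffices to show the following: for every convex combination $u=(u_1,\dots,u_r)$ of basic tuples, some choice of $(g_i)$ has $\sum_i\langle f_i-g_i,u_i\rangle\le3\eta$.

Put $u^*=\max_iu_i$. At each point $v$, give all of $w(v)$ to an index $i$ that maximises $u_i(v)$. For this choice,
$$\sum_i\langle f_i-g_i,u_i\rangle\le\langle\mu_{\tilde X}-w,u^*\rangle .$$

Let $\hat u$ be the average of $J$ independent random basic tuples with mean $u$, and let $\hat u^*=\max_i\hat u_i$. At each point, a basic tuple is a vector in $\mathbb R^r$ of Euclidean length at most $1$. Therefore
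$$\mathbb E|\hat u^*(v)-u^*(v)|\le\big(\mathbb E\|\hat u(v)-u(v)\|_2^2\big)^{1/2}\le J^{-1/2}.$$
Each $\hat u_i$ lies in $\operatorname{Av}(\mathcal A\cup-\mathcal A)$, and at most $J$ of them are nonzero. So $\hat u^*\in\mathcal D$. By (11) and (4),
$$\langle\mu_{\tilde X}-w,u^*\rangle\le2\eta+\langle\mu_{\tilde X}+w,1\rangle J^{-1/2}\le2\eta+KMJ^{-1/2}\le3\eta .$$
This proves (12).

Now assign each $v$ independently to one of $Z_1,\dots,Z_r$, choosing $Z_i$ with probability $g_i(v)/w(v)$. If $w(v)=0$, assign $v$ arbitrarily. For each $i$ and each $\psi\in\mathcal A$, Hoeffding's inequality gives
$$\mathbb P\big(|\langle g_i-w1_{Z_i},\psi\rangle|>\eta\big)\le2e^{-2\eta^2n/K^2}\le2e^{-2n/\ell}.$$
Since $n\ge\ell^{10}$, we have $2r\le e^{n/\ell}$. Also $|\mathcal A|<e^{n/\ell}$. So for some partition, the functions $F_i=f_i-w1_{Z_i}$ satisfy
$$|\langle F_i,\psi\rangle|\le4\eta\qquad\text{for all }i\in[r],\ \psi\in\mathcal A .$$

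In particular $|\langle F_i,\sigma\rangle|\le\varepsilon$ for all $\sigma\in\Sigma$. Since $|F_i|\le K\nu$, Lemma 6(ii) shows that every $Y$-test $\phi$ satisfies
$$|\langle F_i,\phi\rangle|\le4K\gamma+4B\eta\le8K\gamma .$$
Finally $1+w+\mu_{\tilde X}\le2K\nu$, so multilinearity gives
$$\|F_i\|_{1+w+\mu_{\tilde X}}\le(2K)^{k-1}\cdot8K\gamma=\varepsilon .$$
This completes the proof of Theorem 1. ∎

## 3. Proof of Corollary 2

Let $a=a(k,c)$ be small and put $\varepsilon_1=a\varepsilon^2$. Choose $A'$ so that $\varepsilon^{-A'}\ge\varepsilon_1^{-A}$ for all $\varepsilon\le1/2$. Apply Theorem 1 with accuracy $\varepsilon_1$ and $t=\alpha=\varepsilon_1$. Then $K=e^4$ and $\operatorname{Ent}(w)\le2\varepsilon_1$. On $[0,K]$ we have $x\log x-x+1\ge(x-1)^2/(2K)$, so
$$\langle1,(w-1)^2\rangle\le4K\varepsilon_1 .$$

We bound $\|(w-1)1_Z\|_{1+\mu_{\tilde X}}$ for an arbitrary $Z\subseteq V$. The terms coming from $\Sigma$ are at most $\sqrt{4K\varepsilon_1}$. Each other term is at most
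$$\Lambda_1(1+\mu_{\tilde X},\dots,|w-1|,\dots,1+\mu_{\tilde X})\le\Lambda_1(1+w,\dots,|w-1|,\dots,1+w)+k\varepsilon_1 ,$$
by (1) and the case $r=1$ of Theorem 1.

Suppose $|w-1|$ is in position $i$, and put $\phi(x)=n|\{s:s_i=x\}|/|S|$. The last count is at most $(1+K)^{k-1}\langle|w-1|,\phi\rangle$, and (2) gives $\langle\phi,\phi\rangle\le c$. By Cauchy–Schwarz and the triangle inequality, the partition from Theorem 1 satisfies
$$\|f_i-1_{Z_i}\|_{1+\mu_{\tilde X}}\le(k+1)\varepsilon_1+(1+K)^{k-1}\sqrt{4Kc\,\varepsilon_1}\le\varepsilon,$$
provided $a$ is small enough. Taking $r=1$ and $\sigma=1$ gives $|\tilde X|\ge(1-\varepsilon)pn$. ∎

## 4. Proof of Theorem 3

From here on, the constants of Section 2 are no longer in use. We need two standard facts and include their proofs.

**Dense counting.** *If $y$ and $z$ take values in $[0,K]$, then*
$$|d_H(y)-d_H(z)|\le K^{k-1}\sum_j\|y_j-z_j\|_\square. \tag{13}$$

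To see this, replace $y_j$ by $z_j$ one index at a time. In the $j$-th difference, fix the coordinates outside $e_j$. Each other factor is then a $[0,K]$-valued function of at most $\kappa$ coordinates. Writing each such factor as an integral over its level sets shows that their product is $K^{k-1}$ times an average of indicators of boxes.

**Weak regularity** (Frieze and Kannan [5]). *Let $y_j:V_j\to[0,K]$ and $\zeta>0$. There is a partition of $V_j$ into at most*
$$D=2^{\binom q\kappa\lceil K^2/\zeta^2\rceil}$$
*boxes such that the function $\bar y_j$ obtained by averaging $y_j$ over each part satisfies $\|y_j-\bar y_j\|_\square\le\zeta$.*

To see this, start with the trivial partition. While some box violates the bound, refine the partition by the $\binom q\kappa$ sets $\{x:x|_I\in E_I\}$ that define this box. All parts remain boxes. By Cauchy–Schwarz, each step increases $\mathbb E\bar y_j^2$ by at least $\zeta^2$, and this quantity never exceeds $K^2$.

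**Parameters.** Put
$$t=\log\frac4\beta,\quad\alpha=\frac\delta{4k},\quad K=e^{4t/\alpha},\quad\zeta=\frac\delta{10kK^{k-1}},\quad\varepsilon=\frac\zeta{(k+1)D}.$$
Let $C$ be given by Theorem 1 for these values and $c=k2^k$. Put $C_0=2^qC$.

**Admissibility.** Let $V=V_1\cup\dots\cup V_k$, so that $n=kN^q$ and $pn=km$. Let
$$S=\{(x|_{e_1},\dots,x|_{e_k}):x\in[N]^{V(H)}\}.$$
Then $|S|=N^{v(H)}$ and $\Lambda_1(g,\dots,g)=d_H(g)$. Let $\Omega=\{1\}$, and let $\Sigma$ consist of $1$ and the indicators of all boxes.

Two members of $S$ can share elements only in equal positions. For nonempty $I\subseteq[k]$ put $v_I=|\bigcup_{j\in I}e_j|$. At most $N^{2v(H)-v_I}$ pairs agree in exactly the positions in $I$. Since $\tau=p/C\ge N^{-1/m_q(H)}$, we have $\tau^{1-|I|}\le N^{v_I-q}$. So each $I$ contributes at most $k$ to the left side of (2), and (2) holds.

Two edges of $H$ meet in $\kappa$ vertices, so $m_q(H)\ge1/(q-\kappa)$ and $m\ge C_0N^\kappa$. Hence $\log|\Sigma|\le k2^qN^\kappa\le pn/C$. Thus $(S,\Sigma,\Omega)$ is $(c,C,p)$-admissible.

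**The exceptions.** The distribution $\operatorname{Bin}(N^q,p)$ has mean and mode $m$. By Markov's inequality it gives mass at least $1/2$ to $\{0,\dots,2m-1\}$. So it gives mass at least $1/(4m)\ge4^{-m}$ to the value $m$. Each fixed blow-up $G$ therefore satisfies
$$\mathbb P(V_p=G)\ge4^{-km}\binom{N^q}m^{-k}.$$
It follows that the number of blow-ups for which the conclusion of Theorem 1 fails is at most
$$e^{-tkm}4^{km}\binom{N^q}m^k\le\beta^m\binom{N^q}m^k .$$

**Counting.** Let $G$ be any other $\varepsilon$-uniform blow-up. Theorem 1 gives $\tilde G\subseteq G$ with $|G\setminus\tilde G|\le\alpha km=\delta m/4$, together with a weight $w\le K$.

Let $F\subseteq\tilde G$ and $f=\mu_F$. Apply part 2 of Theorem 1 to the decomposition $\mu_{\tilde G}=\mu_F+\mu_{\tilde G\setminus F}$, and put $y=w1_{Z_1}$. By (1), and since $\Sigma$ contains all boxes,
$$|d_H(f)-d_H(y)|\le k\varepsilon,\qquad\|f_j-y_j\|_\square\le k\varepsilon .$$
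As $f\le\mu_G$ and $G$ is $\varepsilon$-uniform, every box $E\subseteq V_j$ satisfies
$$\mathbb E_{V_j}[(y_j-1)1_E]\le(k+1)\varepsilon .$$

Take $\bar y_j$ from weak regularity. Summing the last inequality over the parts on which $\bar y_j>1$ gives $\mathbb E(\bar y_j-1)_+\le D(k+1)\varepsilon=\zeta$. So the $[0,1]$-valued function $z_j=\min(\bar y_j,1)$ satisfies $\|y_j-z_j\|_\square\le2\zeta$.

Let $g$ be $[0,1]$-valued. Apply (13) to $y,z$ with bound $K$, and to $z,g$ with bound $1$. This gives
$$\begin{aligned}|d_H(f)-d_H(g)|&\le k\varepsilon+2kK^{k-1}\zeta+\sum_j\big(\|f_j-g_j\|_\square+k\varepsilon+2\zeta\big)\\&\le\sum_j\|f_j-g_j\|_\square+\delta/2 ,\end{aligned}$$
which proves (a). For (b), take $F=\tilde G$ and $g=1$. The sum of the cut norms is then at most $\delta/4+k\varepsilon\le\delta/2$. ∎

**Deduction of the conjecture of [6].** Isolated vertices of $H$ only multiply all counts by a power of $N$. If $H$ is a matching, the number of canonical copies is always exactly the predicted one.

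For the remaining graphs, it suffices to check that an $(\varepsilon)$-regular pair is $2\varepsilon$-uniform when $\varepsilon\le1/2$. For a box $E_1\times E_2$ with both sides of size at least $\varepsilon N$, this is immediate. Suppose instead that $|E_1|<\varepsilon N$, say. By regularity, the complement of $E_1$ in its class meets at least $(1-\varepsilon)^2m$ edges. So both the number of edges in the box and $p|E_1||E_2|$ lie in $[0,2\varepsilon m]$.

Theorem 3(b) now gives the conjecture, since $G\supseteq\tilde G$. ∎

## 5. Lower tails of Ramsey multiplicities

For $w\ge0$ and $a\ge0$ define
$$\operatorname{mon}_r(w)=\min_{V=Z_1\cup\dots\cup Z_r}\sum_{i=1}^r\Lambda_1(w1_{Z_i},\dots,w1_{Z_i}),$$
$$I_r(a)=\min\{\operatorname{Ent}(w):\operatorname{mon}_r(w)\le a\},$$
where the first minimum is over partitions. Thus $\operatorname{mon}_r(\mu_X)p^k|S|$ is the least number of monochromatic members of $S$ in an $r$-colouring of $X$.

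Replacing $w$ by $\min(w,1)$ increases neither $\operatorname{mon}_r$ nor $\operatorname{Ent}$. So the second minimum is attained at some $w\le1$. Taking $w=0$ shows that $I_r(a)\le1$.

**Theorem 10.** *For all $k\ge2$, $c\ge1$, $r\ge1$ and $0<\varepsilon\le1/2$ there is $C$ such that the following holds. If $(S,\{1\},\{1\})$ is $(c,C,p)$-admissible, $p\le\varepsilon/4$ and $\varepsilon\le a\le1$, then $X=V_p$ satisfies*
$$I_r(a+\varepsilon)-\varepsilon\le-\frac1{pn}\log\mathbb P\big(\operatorname{mon}_r(\mu_X)\le a\big)\le I_r(a-\varepsilon)+\varepsilon .$$

For $r=1$ this is the small-$p$ case of the lower-tail theorem of Kozma and Samotij [8]. See Kwan and Pham [9] for the critical range of $p$, which we do not treat.

*Proof.* For the left inequality we may assume that $I_r(a+\varepsilon)>\varepsilon$. Apply Theorem 1 with $t=I_r(a+\varepsilon)-\varepsilon/2$, $\alpha=\varepsilon/4$ and accuracy $\varepsilon/(4kr)$. Since $t\le1$, one value of $C$ suffices, and (3) gives $r\le n$ when $C$ is large.

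With probability at least $1-e^{-tpn}$ we obtain $w$ with $\operatorname{Ent}(w)<I_r(a+\varepsilon)$, and hence with $\operatorname{mon}_r(w)>a+\varepsilon$. Modelling an optimal colouring of $\tilde X$ and using (1) gives
$$\operatorname{mon}_r(\mu_X)\ge\operatorname{mon}_r(\mu_{\tilde X})\ge\operatorname{mon}_r(w)-\varepsilon>a .$$

The right inequality follows by the usual change of measure. Let $w\le1$ attain $I_r(a-\varepsilon)$. Under the measure $\mathbb Q$, put each $v$ into $X$ independently with probability $pw(v)$. Using an optimal partition for $w$ shows that $\mathbb E_{\mathbb Q}\operatorname{mon}_r(\mu_X)\le a-\varepsilon$. By Markov's inequality, $\mathbb Q(\operatorname{mon}_r(\mu_X)\le a)\ge\varepsilon$.

On the support of $\mathbb Q$,
$$\log\frac{\mathbb Q(X)}{\mathbb P(X)}\le\xi:=\sum_{v\in X}\log w(v)+\frac p{1-p}\sum_{v\in V}(1-w(v)).$$
Under $\mathbb Q$, the variable $\xi$ has mean at most $(\operatorname{Ent}(w)+2p)pn$ and variance at most $p\sum_vw(v)\log^2w(v)\le pn$. By Chebyshev's inequality and (3), for large $C$,
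$$\mathbb Q\big(\xi>(\operatorname{Ent}(w)+3\varepsilon/4)pn\big)\le\frac{16}{\varepsilon^2pn}\le\frac\varepsilon2 .$$
Therefore, again for large $C$,
$$\mathbb P\big(\operatorname{mon}_r(\mu_X)\le a\big)\ge\frac\varepsilon2\,e^{-(\operatorname{Ent}(w)+3\varepsilon/4)pn}\ge e^{-(I_r(a-\varepsilon)+\varepsilon)pn}. \qquad∎$$
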